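\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{invariant}{Invariant}

\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Listing the Smallest Spanning Trees in\\ Logarithmic Worst-Case Time per Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that lists the spanning trees of a weighted graph with $n$ vertices and $m$ edges in order of weight, and spends $O(\log i)$ worst-case time on the $i$'th tree. Its preprocessing takes $O(m\alpha(m,n))$ time, or $O(m)$ expected time. Hence the $k$ smallest spanning trees can be listed in $O(m+k\log k)$ expected time, which is optimal. The previous bound, due to Frederickson [SICOMP 1997] and Eppstein et al.\ [JACM 1997], comes from dynamic minimum spanning forests and costs $O(\sqrt{\min(k,n)})$ time per tree. We also solve the problem deterministically in the EREW PRAM model in polylogarithmic time with $m+k$ processors.
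\end{abstract}

\section{Introduction}

In the \emph{$k$ smallest spanning trees} problem, the input is a connected undirected graph $G=(V,E)$ with $n$ vertices, $m$ edges and weights $w:E\to\mathbb{R}$, and the task is to list its $k$ lightest spanning trees by nondecreasing weight. As is customary, each tree after the first is reported by naming an earlier tree, an edge to remove and an edge to add.

Gabow~\cite{Gabow77} and Katoh et al.~\cite{KIM81} solved the problem in roughly $m$ time per tree. Further progress came together with progress on the dynamic \emph{minimum spanning forest} (MSF) problem. Frederickson~\cite{Fred85} presented the listing problem as an application of his dynamic MSF structure with $O(\sqrt m)$ worst-case update time. Eppstein~\cite{Epp92} showed that the graph can first be shrunk to $O(k)$ edges. Frederickson's ambivalent data structures~\cite{Fred97} and the sparsification technique of Eppstein et al.~\cite{EGIN97} then led to the running time
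\[
O\big(m\log\beta(m,n)+k\sqrt{\min(k,n)}\big),
\]
where $\beta(m,n)\le\log^* n$; see the survey~\cite{EppSurvey}. To our knowledge the dependence on $k$ has not been improved since.

\paragraph{The square root in dynamic MSF.}
For a long time $O(\sqrt n)$ was also the best worst-case update time for dynamic MSF~\cite{Fred85,EGIN97}. Kopelowitz, Porat and Rosenmutter~\cite{KPR18} spread such an update over $O(\sqrt n)$ processors of an EREW PRAM, obtaining $O(\log n)$ time. For maintaining the forest itself, the square root has now been removed. The worst-case update time is $n^{o(1)}$ deterministically~\cite{NSW17,CGLNPS20} and polylogarithmic with randomization~\cite{MPY26}. In the listing problem the square root has remained.

\paragraph{Our results.}
We replace the square root by a logarithm. We work on a RAM in which weights are added, subtracted and compared in constant time. In asymptotic bounds $\log x$ stands for $\max(1,\log_2x)$.

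\begin{theorem}\label{thm:seq}
There is a deterministic algorithm that, after $O(m\alpha(m,n))$ preprocessing time, lists the spanning trees of $G$ by nondecreasing weight and reports the $i$'th tree in $O(\log i)$ worst-case time. With randomization, the preprocessing takes $O(m)$ expected time.
\end{theorem}

The resulting bound of $O(m+k\log k)$ is optimal for algorithms that access the weights through these operations, since on a cycle with $m\ge k$ edges the output sorts the $k$ heaviest edges. Our second result shows that the trees need not be found one after another.

\begin{theorem}\label{thm:par}
There is a deterministic algorithm in the EREW PRAM model that lists the $k$ smallest spanning trees in $\log^{O(1)}(m+k)$ time using $m+k$ processors.
\end{theorem}

\paragraph{Listing spanning trees and dynamic MSF.}
The classical listing algorithms keep many versions of the graph, which branch from one another, and need the cheapest edge exchange in each version. Amortized structures such as that of Holm et al.~\cite{HLT01} lose their guarantees under branching, and the worst-case structures of~\cite{NSW17,CGLNPS20,MPY26} do not maintain the cheapest exchange. We avoid both obstacles by never applying more than one update to any structure. In particular, this paper does not settle the main open question on dynamic MSF itself, which is deterministic polylogarithmic worst-case update time.

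\subsection{Algorithmic Overview}

Most of the algorithm uses only the exchange properties of spanning trees. It is therefore convenient to first prove a version for matroids, in which we count queries to a rank oracle.

\begin{theorem}\label{thm:matroid}
There is a deterministic algorithm that lists the bases of any weighted matroid on $m$ elements by nondecreasing weight, using $O(m\log m)$ initial rank queries and $O(\log i)$ further queries for the $i$'th basis.
\end{theorem}

\paragraph{Swaps and gaps.}
A \emph{swap} exchanges one tree edge for one non-tree edge. The \emph{gap} of an edge is the cost of the cheapest swap that contains it. A spanning tree that is only slightly heavier than the minimum one can differ from it only in edges of small gap. This observation is the basis of Eppstein's reduction to $O(k)$ edges~\cite{Epp92}, where it is applied once, to the input graph.

\paragraph{Nodes and levels.}
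Following Lawler~\cite{Lawler72} and Gabow~\cite{Gabow77}, we partition the spanning trees recursively. A node of the recursion is a subproblem together with its lightest tree. We apply Eppstein's observation at every node, and at every scale. Level $j$ of a node is the minor formed by the edges of its $2^j$ cheapest swaps. It is built only when the search has passed all the swaps of level $j-1$.

\paragraph{One swap away from a static structure.}
Each child of a node lies inside one level of its parent, and its tree differs from the parent's tree by a single swap. After a single swap, the gaps of the non-tree edges, or else those of the tree edges, are given by a simple formula. So a child can read off its cheapest swaps from a static structure stored at its parent, in logarithmic time each. From these swaps it builds its own small levels, and its children never look further up.

\paragraph{Paying for the levels.}
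Every swap that a node has passed corresponds to a tree that has been reported. The same tree may be one swap away from many nodes, so this alone does not pay for the levels. We choose the partition so that the repeated swaps can be charged to the children of the node. The total size of all levels is then linear in the number of reported trees.

\paragraph{Parallel listing.}
A small change makes the relevant part of the recursion only $O(\log k)$ deep. It can then be explored in polylogarithmically many rounds, each of which expands all the nodes that currently appear to be needed.

\subsection{Other Related Work}

\paragraph{Related work on spanning trees and matroids.}
For planar graphs, Frederickson~\cite{Fred97} obtained $O(n+k\log^3n)$ time. Kapoor and Ramesh~\cite{KR95} list \emph{all} $N$ spanning trees in order of weight in $O(N\log n+nm)$ time, but this is not a bound on the time needed for the first $k$. The general schemes of Lawler~\cite{Lawler72} and of Hamacher and Queyranne~\cite{HQ85} apply to matroids, and solve new optimization problems for each reported basis.

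\paragraph{Related work on shortest paths.}
For the $k$ shortest paths problem, Eppstein~\cite{Epp98} achieved $O(\log i)$ time for the $i$'th path, and Ruppert~\cite{Ruppert00} gave a parallel algorithm with polylogarithmic time. Theorems~\ref{thm:seq} and~\ref{thm:par} are the counterparts of these results for spanning trees.

\subsection{Organization}
Section~\ref{sec:matroid} describes the algorithm for matroids and proves Theorem~\ref{thm:matroid}. Section~\ref{sec:graph} implements it for graphs and proves Theorem~\ref{thm:seq}. Section~\ref{sec:par} proves Theorem~\ref{thm:par}.

\section{Listing the Bases of a Matroid - Proof of Theorem~\ref{thm:matroid}}\label{sec:matroid}

\subsection{Preliminaries}

Fix a matroid with ground set $E$ and weights $w$. For a graph, the elements are the edges and the bases are the spanning trees. Order the elements by weight, breaking ties by index, and denote this total order by $\prec$. When applied to elements, the words \emph{lighter} and \emph{heavier} refer to $\prec$.

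A \emph{swap} of a basis $T$ is a pair $(f,e)$ with $f\in T$ and $e\notin T$ such that $T-f+e$ is a basis. Its \emph{cost} is $w(e)-w(f)$. A \emph{region} is a pair $(T,X)$, where $T$ is a basis and $X\subseteq E$, such that $f\prec e$ for every swap $(f,e)$ of $T$ with $f,e\in X$. We call these the swaps of the region, and we call the elements of $X$ \emph{free}. The \emph{family} of the region is
\[
\B(T,X)=\{T' : T' \text{ is a basis and } T\sd T'\subseteq X\}.
\]
A basis $T'$ \emph{flips} the elements of $T\sd T'$. The \emph{gap} of a free element is the least cost of a swap of the region that contains it, or $\infty$ if there is none. If $(T,X)$ is a region then so is $(T,Y)$ for every $Y\subseteq X$. If $T_0$ is the basis found by the greedy algorithm, then $(T_0,E)$ is a region whose family consists of all bases.

\begin{lemma}\label{lem:gap}
Let $(T,X)$ be a region and let $T'\in\B(T,X)$. Then $w(T')\ge w(T)$, and $w(T')-w(T)$ is at least the gap of every element that $T'$ flips.
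\end{lemma}
\begin{proof}
By Brualdi's theorem~\cite{Brualdi69} there is a bijection $\phi:T\setminus T'\to T'\setminus T$ such that every pair $(f,\phi(f))$ is a swap of $T$. These are swaps of the region, so their costs are nonnegative. The costs add up to $w(T')-w(T)$, and every flipped element is in one of the swaps.
\end{proof}

We use duality as follows. Pass to the dual matroid, negate the weights and reverse $\prec$. Then a swap $(f,e)$ of $T$ becomes a swap $(e,f)$ of $E\setminus T$ with the same cost. Thus regions and gaps are preserved, while the elements inside and outside of the basis exchange roles. The next lemma is the standard description of a pivot.

\begin{lemma}\label{lem:pivot}
Let $(f,e)$ be a swap of $T$, let $T'=T-f+e$, and let $f'\in T-f$ and $e'\notin T+e$.
\begin{enumerate}
\item[(a)] The pair $(e,e')$ is a swap of $T'$ if and only if $(f,e')$ is a swap of $T$.
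\item[(b)] If $(f,e')$ or $(f',e)$ is not a swap of $T$, then $(f',e')$ is a swap of $T'$ if and only if it is a swap of $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because $T'-e+e'=T-f+e'$. If $(f,e')$ is not a swap of $T$, then the unique circuit in $T+e'$ avoids $f$, and so it is also the unique circuit in $T'+e'$. This proves the first case of (b). The second case is its dual.
\end{proof}

\subsection{The Data Structure}\label{sec:ds}

\paragraph{Batches.}
A \emph{batch} is a triple $(T,X,Z)$, where $(T,X)$ is a region and $Z$ is a subset of $X\cap T$ or of $X\setminus T$. Its \emph{size} is $|X|$. Each element of $Z$ that is in some swap of $(T,X)$ defines a \emph{child} of the batch.
\begin{itemize}
\item Suppose $Z\subseteq T$ and $f\in Z$. Let $e$ be the lightest element of $X$ for which $(f,e)$ is a swap. The child is $\big(T-f+e,\ X\setminus\{z\in Z:z\preceq f\}\big)$. We call $f$ its \emph{fixed element} and $e$ its \emph{partner}.
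\item Suppose $Z\cap T=\emptyset$ and $e\in Z$. Let $f$ be the heaviest element of $X$ for which $(f,e)$ is a swap. The child is $\big(T-f+e,\ X\setminus\{z\in Z:z\succeq e\}\big)$. Its fixed element is $e$ and its partner is $f$.
\end{itemize}
The two cases are dual to each other. In both, the partner is free in the child and the fixed element is not.

\begin{lemma}\label{lem:batch}
Every child of a batch $(T,X,Z)$ is a region. The families of the children partition the bases of $\B(T,X)$ that flip an element of $Z$.
\end{lemma}
\begin{proof}
By duality assume $Z\subseteq T$, and consider the child with fixed element $f$ and partner $e$. If $(e,e')$ is a swap of $T-f+e$ between its free elements, then $(f,e')$ is a swap of $T$, and so $e\prec e'$ by the choice of $e$. Let $(f',e')$ be any other swap between its free elements. If it is a swap of $T$ then $f'\prec e'$. Otherwise, by Lemma~\ref{lem:pivot}(b), both $(f',e)$ and $(f,e')$ are swaps of $T$, and so $f'\prec e\prec e'$. Hence the child is a region.

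Its family consists of exactly those bases of $\B(T,X)$ for which $f$ is the lightest flipped element of $Z$. An element that defines no child is never flipped, by Lemma~\ref{lem:gap}.
\end{proof}

\paragraph{Streams and levels.}
A \emph{stream} of a region $(T,X)$ is a sequence of distinct swaps of the region, of nondecreasing cost, in which every element of finite gap occurs in a swap whose cost is its gap. For example, the sorted list of all swaps is a stream.

Given a stream, let $Y_j$ be the set of elements in its first $2^j$ swaps, and let $c_j$ be the cost of swap number $2^j$. Put $Y_{-1}=\emptyset$ and $c_{-1}=0$. Split $Y_j\setminus Y_{j-1}$ into the part inside $T$ and the part outside $T$. Call the larger part $Z_j$ and the other part $Z'_j$. \emph{Level $j$} consists of the two batches
\[
(T,\ Y_j,\ Z_j)\qquad\text{and}\qquad(T,\ Y_j\setminus Z_j,\ Z'_j),
\]
each of size at most $2^{j+1}$. The first $j\ge0$ for which the stream has fewer than $2^j$ swaps is the \emph{last} level. For this $j$, the set $Y_j$ consists of all elements of the stream, and $c_j$ is not used.

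\begin{lemma}\label{lem:levels}
The levels of a region $(T,X)$ have the following properties.
\begin{enumerate}
\item[(a)] $\B(T,Y_j)$ is the disjoint union of $\B(T,Y_{j-1})$ and the families of the children of level $j$. For the last level, $\B(T,Y_j)=\B(T,X)$.
\item[(b)] If $j$ is not the last level, every basis in $\B(T,X)\setminus\B(T,Y_j)$ has weight at least $w(T)+c_j$.
\item[(c)] If $j$ is not the last level, at least $|Y_j|/2$ children of levels $0,\dots,j$ have a basis of weight at most $w(T)+c_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim of (a) follows by applying Lemma~\ref{lem:batch} to the two batches. An element outside $Y_j$ has gap at least $c_j$, and it has infinite gap if $j$ is the last level. So Lemma~\ref{lem:gap} gives the second claim of (a), and (b).

For (c), let $i\le j$ and $x\in Z_i$. The first swap of the stream that contains $x$ lies inside $Y_i$ and costs at most $c_j$. So $x$ defines a child of the first batch of level $i$, whose basis has weight at most $w(T)+c_j$. Finally, $\sum_{i\le j}|Z_i|\ge|Y_j|/2$.
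\end{proof}

\paragraph{Nodes.}
The algorithm explores a rooted tree of \emph{nodes}. A node $v$ is a region $(T_v,X_v)$ together with a stream. The root is $(T_0,E)$, and the children of a node are the children of its levels. Free sets shrink from parent to child, so by Lemma~\ref{lem:levels}(a) every basis equals $T_v$ for exactly one node $v$. The nodes whose families contain this basis are $v$ and its ancestors.

The following lemma pays for the levels.

\begin{lemma}\label{lem:count}
Let $\F$ be a set of bases and let $U$ be a set of nodes. Suppose that each $v\in U$ has a level $j=j(v)\ge0$, other than its last, such that $\F$ contains every basis of $\B(T_v,Y_j)$ of weight at most $w(T_v)+c_j$. Then $\sum_{v\in U}2^{j(v)}\le3|\F|$.
\end{lemma}
\begin{proof}
Consider the first $2^{j(v)}$ swaps of each $v\in U$. Call such a swap \emph{old} if it contains the partner of $v$, and \emph{new} otherwise. All swaps of the root are new.

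The old swaps of $v$ share an element, so there are at most $|Y_{j(v)}|$ of them. By Lemma~\ref{lem:levels}(c) this is at most twice the number of children $u$ of $v$ with $T_u\in\F$. Hence there are at most $2|\F|$ old swaps in total.

A new swap of $v$ produces a basis $T^*\in\F$ in the family of $v$, with $|T^*\sd T_v|=2$. If $v$ has a parent $p$, then the swap avoids both the partner and the fixed element of $v$, and so $|T^*\sd T_p|=4$. Now follow the path of nodes $u$ whose families contain $T^*$. Each step down changes two elements of the current basis. One of them is the fixed element, on which the basis disagreed with $T^*$ before the step and agrees after it. Therefore $|T^*\sd T_u|$ never increases along the path, and $v$ is the first node at which it equals $2$. So $T^*$ determines $v$ and the swap, and there are at most $|\F|$ new swaps in total.
\end{proof}

\subsection{Producing the Streams}\label{sec:streams}

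Once the root is set up, the algorithm accesses the matroid through one operation on batches $(T,X,Z)$.
\begin{itemize}
\item \texttt{Scan}$(T',z,A)$ - List the elements of $A$ that form a swap of $T'$ with $z$. They are listed from heavy to light if $z\notin T'$, and from light to heavy if $z\in T'$. Here $A$ is $Z$ or $X\setminus Z$, the basis $T'$ is $T$ or the basis of a child, and $z\in X\setminus(T\sd T')$.
\end{itemize}
A scan is run lazily. A \emph{scan step} returns its next element or reports that there is none.

We repeatedly use the following standard method for listing the entries of a range in sorted order. Keep a priority queue of subranges, keyed by their minimum entries. To get the next entry, extract a subrange, report its minimum, and insert the two subranges on either side of that entry. We call this \emph{listing by splitting}.

\begin{lemma}\label{lem:stream}
A batch of size $s$ can be preprocessed, and its children found, with $O(s)$ scan steps and $O(s\log s)$ additional time. Afterwards, for each child, the sorted list of all its swaps can be produced lazily, so that the first $t$ swaps cost $O(t)$ scan steps and $O(t\log s)$ additional time.
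\end{lemma}
\begin{proof}
By duality assume $Z\subseteq T$.

\emph{Preprocessing.}
One scan step per element of $Z$ finds the partners. A child is stored as its fixed element, its partner, the weight of its basis and a pointer to the batch. For every $e'\in X\setminus T$, two scan steps find the heaviest element $p(e')$ of $X\setminus Z$ and the heaviest element $q(e')$ of $Z$ that form a swap of $T$ with $e'$, if they exist. One array holds the elements $e'$ sorted by $w(e')-w(p(e'))$. A second array holds them sorted by $q(e')$ in the order $\prec$, together with a segment tree for range minima of $w(e')-w(q(e'))$. An element is left out of an array if the value needed there is undefined.

\emph{The gaps in a child.}
Let $(T',X')$ be the child with fixed element $f$ and partner $e$. Its free elements outside $T'$ are the elements $e'\ne e$ of $X\setminus T$. We claim that the gap of $e'$ in the child is the least of those of the following values that apply:
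\begin{enumerate}
\item $w(e')-w(p(e'))$, if $p(e')$ exists;
\item $w(e')-w(q(e'))$, if $q(e')$ exists and $q(e')\succ f$;
\item $w(e')-w(e)$, if $(f,e')$ is a swap of $T$.
\end{enumerate}
The least of the first two values is the least cost of a swap $(f',e')$ of $T$ with $f'\in X'$. If $(f,e')$ is not a swap of $T$, then by Lemma~\ref{lem:pivot} the element $e'$ is in the same swaps of $T$ and of $T'$, and the claim follows. Otherwise $(e,e')$ is a swap of $T'$, and its cost is the third value. An element $f'\in X'\cap T$ can give a smaller value only if $f'\succ e$. In that case $(f',e)$ is not a swap of $T$, because $(T,X)$ is a region. By Lemma~\ref{lem:pivot}(b), $(f',e')$ is then a swap of $T'$ if and only if it is a swap of $T$. This proves the claim.

Each of the three kinds of values can be listed in increasing order. The first kind is read from the first array. The second is obtained from a suffix of the second array through listing by splitting. The third is given by \texttt{Scan}$(T,f,X\setminus Z)$. We merge the three lists, discarding $e$ and all repeated occurrences of an element. This lists the elements $e'$ by nondecreasing gap, and the first $t$ of them use $O(t)$ list entries.

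\emph{The swaps of a child.}
To list the swaps that contain a given $e'$ by nondecreasing cost, merge \texttt{Scan}$(T',e',X\setminus Z)$ with \texttt{Scan}$(T',e',Z)$, and stop the second scan when it reaches an element lighter than $f$. We merge these lists, over all $e'$, in a priority queue. The lists are opened in order of gap, and a list is opened when the first swap of the previous list is output. An unopened list then contains no swap that is cheaper than the minimum in the queue. Producing $t$ swaps opens at most $t+1$ lists and uses $O(t)$ scan steps. Since $t\le s^2$, each queue operation costs $O(\log s)$ time.
\end{proof}

The root has no parent, so it gets a different stream.

\begin{lemma}\label{lem:root}
Suppose that a cheapest swap of $T_0$ is given for every element of finite gap. After $O(m)$ preprocessing time, the first $t$ swaps of a stream of the root can be produced lazily in $O(t\log t)$ time.
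\end{lemma}
\begin{proof}
The given swaps, sorted by cost and without repetitions, form a stream. Each swap is given at most twice. Arrange them in a binary heap in $O(m)$ time, and traverse the heap from its top with an auxiliary priority queue. This queue has size $O(t)$.
\end{proof}

\subsection{Reporting the Bases}\label{sec:events}

The algorithm keeps a priority queue with two kinds of \emph{events}.
\begin{itemize}
\item \texttt{Report}$(v)$ has key $w(T_v)$ and size $1$, and \emph{covers} the family of $v$. It reports $T_v$, as a swap applied to the basis of the parent of $v$, and inserts \texttt{Build}$(v,0)$.
\item \texttt{Build}$(v,j)$ has key $w(T_v)+c_{j-1}$ and size $2^j$, and covers $\B(T_v,X_v)\setminus\B(T_v,Y_{j-1})$. It advances the stream of $v$ to $2^j$ swaps, preprocesses the two batches of level $j$, and inserts \texttt{Report}$(u)$ for each of their children $u$. Unless $j$ is the last level, it also inserts \texttt{Build}$(v,j+1)$.
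\end{itemize}
Initially the queue contains the \texttt{Report} event of the root. The algorithm repeatedly extracts and executes an event of minimum key. Ties are broken in favor of the deeper node. By Lemmas~\ref{lem:gap} and~\ref{lem:levels} the following holds between events.

\begin{invariant}\label{inv:cover}
The sets covered by the events in the queue partition the unreported bases. The key of an event is at most the weight of every basis that it covers.
\end{invariant}

It follows that every basis is reported exactly once, and in order of weight.

\begin{lemma}\label{lem:total}
At any time when $i\ge1$ bases have been reported, the events extracted so far have total size $O(i)$.
\end{lemma}
\begin{proof}
Consider the moment at which \texttt{Build}$(v,j+1)$ is extracted, where $j\ge0$. An unreported basis of $\B(T_v,Y_j)$ is covered by an event of a proper descendant of $v$. If the weight of this basis were at most $w(T_v)+c_j$, that event would have been extracted first, by Invariant~\ref{inv:cover} and the rule for ties. So all bases of $\B(T_v,Y_j)$ of weight at most $w(T_v)+c_j$ have been reported.

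Let $\F$ be the set of reported bases. Let $U$ be the set of nodes $v$ for which \texttt{Build}$(v,1)$ has been extracted, and let \texttt{Build}$(v,j(v)+1)$ be the last extracted event of $v\in U$. Lemma~\ref{lem:count} applies, so the \texttt{Build} events of these nodes have total size at most $\sum_{v\in U}4\cdot2^{j(v)}\le12i$. The remaining extracted events have size $1$, and there are at most $2i+1$ of them.
\end{proof}

Consequently, while $i$ bases have been reported, the queue and every batch have size $O(i)$. By Lemmas~\ref{lem:stream} and~\ref{lem:root}, the algorithm uses $O(i)$ scan steps and $O(i\log i)$ additional time before it reports the next basis or terminates.

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
\emph{Scans.}
Let $r$ be the rank function. For $z\notin T'$, a set $P\subseteq T'$ contains an element that forms a swap with $z$ if and only if $r((T'\setminus P)+z)>|T'\setminus P|$. For $z\in T'$, a set $P$ disjoint from $T'$ contains such an element if and only if $r((T'-z)\cup P)=|T'|$. So a scan step in a batch of size $s$ is a binary search with $O(\log s)$ queries.

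\emph{Initialization.}
The greedy algorithm finds $T_0$ with $m$ queries. One binary search per element finds the swaps required by Lemma~\ref{lem:root}, using $O(m\log m)$ queries in total.

\emph{Worst-case cost.}
After the initialization, the first $i$ bases are found within $\tau(i)=Ci\log_2(i+1)$ queries, for some constant $C$. We use the usual buffering argument. The bases that are found are placed in a first-in first-out buffer. When the $i$'th basis is requested, we resume the computation until it has made $\tau(i)$ queries in total, and return the next basis from the buffer. This takes $\tau(i)-\tau(i-1)=O(\log i)$ queries.
\end{proof}

\section{Sequential Listing of Spanning Trees - Proof of Theorem~\ref{thm:seq}}\label{sec:graph}

\paragraph{The data structure.}
The \emph{graph} of a region $(T,X)$ is obtained from $G$ by contracting the edges of $T\setminus X$ and deleting the other edges outside $X$. It has edge set $X$, and $T\cap X$ is a spanning tree of it. Its spanning trees correspond to the members of $\B(T,X)$. Each batch stores its graph, with the tree rooted and the vertices numbered in preorder. The vertices below a tree edge then form an interval, which is stored with the edge. The same information is computed for $G$ and $T_0$. Inside such a graph we write $T$ for $T\cap X$.

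\subsection{Building the Graph of a Batch}

\begin{lemma}\label{lem:minor}
For a node $v$ and a set $Y\subseteq X_v$, the graph of $(T_v,Y)$ can be built in $O(1+|Y|\log|Y|)$ time.
\end{lemma}
\begin{proof}
We work in the graph of the batch of which $v$ is a child. Let $T$ be its tree, so that $T_v=T-f+e$. Remove $f$ and the edges of $Y\cap T$ from $T$. The component of a vertex is determined by the innermost interval of a removed edge that contains it, or by the absence of such an interval. We find this component for all endpoints of the edges in $Y+e$, by sorting them together with the ends of the intervals and sweeping with a stack. If $e\notin Y$, we merge the two components that $e$ joins. We now have the components of $T_v\setminus Y$, which are the vertices of the required graph. If $v$ is the root, we do the same in $G$, without $f$ and $e$.
\end{proof}

\subsection{Implementing the Scans}

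\begin{lemma}\label{lem:scan}
The graph of a batch of size $s$ can be preprocessed in $O(s\log s)$ time so that each scan step costs $O(\log s)$ time.
\end{lemma}
\begin{proof}
The structures below are built separately for $A=Z$ and $A=X\setminus Z$. We describe a scan for $T'=T-f+e$. A scan for $T'=T$ is the first case in each of the two parts. The intervals tell in constant time whether two given edges form a swap of $T$.

\emph{Scanning a non-tree edge $z$.}
We must list the edges of $A$ on the path of $T'$ between the endpoints of $z$. If $(f,z)$ is not a swap of $T$, this is a path of $T$. Otherwise it consists of $e$ and two paths of $T$. So apart from $e$ it is a union of $O(1)$ vertical paths of $T$. For each vertex and each $i$ we store its $2^i$'th ancestor and the heaviest edge of $A$ on the way there. This table gives lowest common ancestors, and the heaviest edge of $A$ on a vertical path, in $O(\log s)$ time. We now use listing by splitting, with maxima in place of minima.

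\emph{Scanning a tree edge $z$.}
We must list the edges of $A$, other than $z$, that join the two components of $T'-z$. If $(z,e)$ is not a swap of $T$, these are the components of $T-z$. Otherwise $T-f-z$ has three components, and $e$ joins the two that are incident to only one of $f$ and $z$. The third is a component of $T'-z$. In both cases one side of the cut is a union of at most three preorder intervals. The only edge of $T-z$ that can cross the cut is $f$, and we treat it separately.

Sort the endpoints of the edges of $A\setminus T$ by preorder number, and represent each of these edges by the pair of ranks of its endpoints. The resulting points have distinct coordinates, and the edges that cross the cut are the points in $O(1)$ disjoint rectangles. By a result of Gabow, Bentley and Tarjan~\cite{GBT84}, $s$ weighted points in the plane can be preprocessed in $O(s\log s)$ time so that the lightest point in an axis-parallel rectangle is found in $O(\log s)$ time. We use listing by splitting, where a rectangle is split at the first coordinate of its lightest point.
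\end{proof}

\subsection{Reporting the Trees}

\begin{proof}[Proof of Theorem~\ref{thm:seq}]
\emph{Preprocessing.}
The minimum spanning tree $T_0$ can be found in $O(m\alpha(m,n))$ deterministic time~\cite{Chazelle00}, or in $O(m)$ expected time~\cite{KKT95}. Finding a cheapest swap for every edge is the sensitivity analysis problem. It is also solved in $O(m\alpha(m,n))$ deterministic time~\cite{Tarjan82}, or in $O(m)$ expected time~\cite{DRT92}. We then number $T_0$ in preorder and apply Lemma~\ref{lem:root}.

\emph{Time cost.}
We run the algorithm of Section~\ref{sec:events}, and apply Lemmas~\ref{lem:minor} and~\ref{lem:scan} to every new batch. By Lemma~\ref{lem:total}, the batches built before the $i$'th tree is found have total size $O(i)$, and $O(i)$ scan steps are made. So the first $i$ trees are found in $O(i\log i)$ time. Buffering, as in the proof of Theorem~\ref{thm:matroid}, turns this into $O(\log i)$ worst-case time for the $i$'th tree.
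\end{proof}

\section{Parallel Listing of Spanning Trees - Proof of Theorem~\ref{thm:par}}\label{sec:par}

In this section $\tilde O(\cdot)$ hides factors that are polylogarithmic in $m+k$. It suffices to achieve $\tilde O(1)$ time and $\tilde O(m+k)$ work with concurrent reads, because these can be simulated on an EREW PRAM with logarithmic overhead. We freely use standard parallel algorithms for sorting, prefix sums, minimum spanning trees and computations on rooted trees~\cite{JaJa92}.

\paragraph{The data structure.}
We make two changes to Section~\ref{sec:matroid}. First, we add $\varepsilon^i$ to the weight of the $i$'th edge, where $\varepsilon$ is infinitesimal. All spanning trees then have distinct weights, and all swaps of a tree have distinct costs. Each node stores $T_v\sd T_0$ explicitly. We only create nodes of depth $\tilde O(1)$, so these sets have size $\tilde O(1)$ and perturbed weights are compared in $\tilde O(1)$ time.

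Second, we give the partners a level of their own. Let $Q_v$ be the set of free edges of $v$ that are the partner of $v$ or of one of its ancestors. Its size is at most the depth of $v$. We put $Y_{-2}=\emptyset$ and $Y_{-1}=Q_v$, and we add $Q_v$ to $Y_j$ for every $j\ge0$. The definition in Section~\ref{sec:ds} now also gives a level $-1$. The event \texttt{Report}$(v)$ builds this level and creates the \texttt{Report} events of its children.

Parts (a) and (b) of Lemma~\ref{lem:levels} are unaffected. In part (c), the number of children becomes at least $(|Y_j|-|Q_v|)/2$. The proof of Lemma~\ref{lem:count} therefore gives
\begin{equation}\label{eq:count}
\sum_{v\in U}2^{j(v)}\le3|\F|+\sum_{v\in U}|Q_v|.
\end{equation}

\subsection{Bounding the Depth}

\begin{lemma}\label{lem:depth}
If $T_v$ is one of the $k$ smallest spanning trees, then $v$ has depth at most $4\log_2k$.
\end{lemma}
\begin{proof}
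For $A\subseteq T_v\setminus T_0$, let $T_A$ be the lightest spanning tree that contains $A$. An edge outside $T_0\cup A$ is the heaviest edge of a cycle whose other edges are in $T_0$. It remains the heaviest edge of a cycle after $A$ is contracted, so it is not in $T_A$. Hence $T_A\setminus T_0=A$, and the trees $T_A$ are distinct. None of them is heavier than $T_v$. It follows that $|T_v\sd T_0|\le2\log_2k$.

Consider the path from the root to $v$. Suppose that a step goes from a node $u$ to a child of level $j\ge0$. The fixed edge of this child is free in $u$ and is not in $Q_u$, so no earlier step has changed it. No later step changes it either, and so it belongs to $T_v\sd T_0$. Thus there are at most $2\log_2k$ such steps. Let $u$ be the first node at which the path uses level $-1$, if there is one. Then $u$ has depth at most $2\log_2k$, and so $|Q_u|\le2\log_2k$. From $u$ onward each step fixes a different edge of $Q_u$, so at most $2\log_2k$ steps remain.
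\end{proof}

\subsection{Executing an Event}

\begin{lemma}\label{lem:parevent}
After $\tilde O(1)$ time and $\tilde O(m)$ work, an event of size $t=\tilde O(k)$ at a node of depth $\tilde O(1)$ can be executed in $\tilde O(1)$ time and $\tilde O(t)$ work.
\end{lemma}
\begin{proof}
\emph{Batches.}
The construction in Lemma~\ref{lem:minor} consists of sorting and parenthesis matching, both of which run in parallel. We replace listing by splitting with presorted arrays. For paths, we take a heavy path decomposition and store a sorted array for every dyadic segment of a heavy path. For rectangles, we store a sorted array at every node of a two-dimensional range tree. For the second array of Lemma~\ref{lem:stream}, we store a sorted array for every dyadic segment.

For a batch of size $s$ this takes $\tilde O(1)$ time and $\tilde O(s)$ work. Every scan, and each of the three lists in Lemma~\ref{lem:stream}, is now the merge of $O(\log^2s)$ sorted arrays. So its first $t$ entries are found in $\tilde O(1)$ time and $\tilde O(t)$ work, by sorting the first $t$ entries of all these arrays. In particular, the preprocessing of Lemma~\ref{lem:stream} runs in parallel. Applying the same structures to $G$ and $T_0$ gives a cheapest swap for every edge, and sorting these swaps gives the stream of the root.

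\emph{Streams.}
It remains to find the $t$ cheapest swaps of a child. We use the notation of Lemma~\ref{lem:stream}; the dual case is symmetric. These swaps involve only the $t$ edges $e'$ of smallest gap. Each of these edges is among the first $t+1$ entries of a list that attains its gap, so they can be found by sorting.

We must now select the $t$ smallest entries from at most $t$ sorted lists, one for each $e'$. Fetch the first entry of each list. Then repeat the following $\lceil\log_2t\rceil$ times: find the $t$ smallest fetched entries, and double the fetched prefix of every list whose last fetched entry is among them. Each repetition fetches at most $t$ new entries. A list that is not doubled in some repetition has no further entry that is needed, and from a list that is always doubled we fetch at least $t$ entries or the whole list. So in the end the $t$ smallest entries have been fetched.
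\end{proof}

\subsection{Reporting the Trees}

\begin{proof}[Proof of Theorem~\ref{thm:par}]
Let $\F$ be the set of the $k$ smallest spanning trees. Call an event \emph{relevant} if its key is at most the largest weight in $\F$. If $G$ has fewer than $k$ spanning trees, let $\F$ consist of all of them. The key of an event is at least the key of the event that creates it, so relevant events are created by relevant events.

\emph{The relevant events.}
A relevant event belongs to a node $v$ with $T_v\in\F$, and $|Q_v|\le4\log_2k$ by Lemma~\ref{lem:depth}. If \texttt{Build}$(v,j+1)$ is relevant and $j\ge0$, then $\F$ contains all trees of weight at most $w(T_v)+c_j$. Using~\eqref{eq:count} as in the proof of Lemma~\ref{lem:total}, we find that the relevant events have total size at most some $B=O(k\log k)$. In particular, each node has $O(\log k)$ relevant events. By Lemma~\ref{lem:depth}, every relevant event is therefore reached from the first event by a chain of at most some $D=O(\log^2k)$ events.

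\emph{The algorithm.}
We start with the \texttt{Report} event of the root and run $D$ rounds. In each round we sort all the events created so far by key, and take the longest prefix whose total size is at most $B$. We execute in parallel those events of the prefix that have not yet been executed, except that nothing is written to the output. The relevant events precede all others and have total size at most $B$. So every relevant event is executed in the round after its creation. After the last round we output the trees of the $k$ \texttt{Report} events with the smallest keys, in sorted order.

\emph{Time cost.}
All created nodes have depth at most $D$. By Lemma~\ref{lem:parevent}, a round takes $\tilde O(1)$ time and $\tilde O(k)$ work, and it creates $\tilde O(k)$ events. The total is $\tilde O(1)$ time and $\tilde O(m+k)$ work.
\end{proof}

\section{Conclusion}

The spanning trees of a weighted graph can be listed in order at logarithmic worst-case cost per tree, and the first $k$ of them can be found in polylogarithmic parallel time with near-linear work. The sorting lower bound does not apply if the $k$ trees may be reported in any order, and we leave open whether $O(m+k)$ time suffices in that case. Our method uses the fact that a node only ever needs its cheapest swaps, and so it does not handle arbitrary updates. We also leave open whether the cheapest swap of a fully dynamic MSF can be maintained in polylogarithmic time.

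\end{document}
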